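# Every Euler system is basic

Claude

*Autonomous unpublished manuscript*

### Coleman's conjecture for p-adic representations, without a big image hypothesis

**Abstract.** We prove that every Euler system of the natural rank for a semisimple $p$-adic representation of a number field comes from the determinant of Galois cohomology, once the omitted bad Euler factors are restored. If the field has a complex place, there is no further hypothesis. Otherwise we need only a positivity condition at the real places. In particular, the Euler system bound in Iwasawa theory holds integrally and equivariantly without the usual element $\tau$. We deduce Kato's integral divisibility for all residually irreducible newforms at odd primes, and a $p$-adic Coleman conjecture over every number field. We also complete the proof of the equivariant Tamagawa number conjecture at $s=0$ for abelian extensions of imaginary quadratic fields.

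## 1. Introduction

### 1.1. The problem and previous results

Coleman conjectured that circular distributions are essentially multiples of the cyclotomic one. Burns and Seo proved a $p$-adic form of this [BSe, Thm. 3.1, Prop. 5.3]. The general question is whether all Euler systems have a single source. Burns and Sano [BSa] constructed *basic* Euler systems from determinants of cohomology. That there are no others was conjectured for $\mathbb G_m$ in [BDSS], and asked for general representations by Daoud [Da]. Being basic is the equivariant form of Kolyvagin's bound on Selmer groups.

The best previous results I know are these.

* The general bounds of Kato, Perrin-Riou and Rubin (see [Ru1], [Ka, Thm. 13.4]) assume irreducibility and an element $\tau$, trivial on $\mu_{p^\infty}$, with $T/(\tau-1)T$ of rank one. This condition is still assumed in the integral form of Mazur's main conjecture in [BCS].
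* Under this and further residual and local hypotheses, the values of an Euler system are basic [BSS], [BDSS], [Da].
* For $\mathbb G_m$ over $\mathbb Q$ see [BDS]. Over $\mathbb Q$ and imaginary quadratic fields, [BBDS] proves a Scarcity Conjecture after inverting $2$ and the ramified primes, assuming that $\mu$-invariants vanish.
* Bullach and Burns [BB] remove hypotheses on $\mu$-invariants. They prove the $p$-part of the equivariant Tamagawa number conjecture (eTNC) over imaginary quadratic fields for $p>3$; for split $p$ see [BH]. Their theorem for elliptic curves assumes that $p>3$ and that the Galois image contains $\mathrm{SL}_2(\mathbb Z_p)$.

For elliptic curves over $\mathbb Q$ there is also an Euler system bound at $2$ in [BT], and [OAI] announces the BSD formula in corank at most one without residual hypotheses. I have not examined the proof of the latter, and use neither.

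### 1.2. The main theorem

Fix a number field $k$, any prime $p$, and the ring of integers $\mathcal O$ of a finite extension of $\mathbb Q_p$. Let $T$ be a free $\mathcal O$-module of rank $d\ge1$ with a continuous $G_k$-action. Assume it is unramified outside a finite set $S_0$ containing the places above $p\infty$. Put $V=T[1/p]$ and let $\bar T$ be the residual representation.

Write $G_v$ for a decomposition group and $\phi_v$ for an arithmetic Frobenius element. For real $v$, let $\iota_v$ be complex conjugation and put $T_v^-=\ker(1+\iota_v)$. If $k$ has $r_2$ complex places, the natural rank is
$$r=r_2d+\sum_{v\text{ real}}\operatorname{rank}T_v^- .$$

**Hypothesis (H).** $V$ is semisimple, and at least one of the following holds:

* (a) $k$ has a complex place;
* (b) $\bar T$ is absolutely irreducible and $r\ge1$;
* (c) $p$ is odd, and on each composition factor of $\bar T\otimes\bar{\mathbb F}_p$ some $\iota_v$ acts non-trivially.

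Let $\mathcal K/k$ be an abelian pro-$p$ extension, split at infinity. Assume it contains the cyclotomic $\mathbb Z_p$-extension $k_\infty$ and, for all but finitely many primes $\mathfrak q$, the $p$-part $k(\mathfrak q)$ of the ray class field modulo $\mathfrak q$.

A *level* is a finite extension $L$ of $k_\infty$ in $\mathcal K$. Put $\Lambda_L=\mathcal O[[\operatorname{Gal}(L/k)]]$, with total ring of fractions $Q_L$. Let $S_L$ be $S_0$ together with the primes ramified in $L$. Let $\mathbb T_L=T\otimes\Lambda_L$, where $g\in G_k$ acts on $\Lambda_L$ by $g^{-1}$. Writing $G_S$ for the Galois group of the maximal extension unramified outside $S$, put
$$H^1_L=H^1(G_{S_L},\mathbb T_L),\qquad C_L=R\Gamma(G_{S_L},\mathbb T_L),\qquad P_v=\det(1-\phi_v\mid\mathbb T_L(-1))\quad(v\notin S_L).$$
If $p=2$, replace $C_L$ by the fibre of its map to $\bigoplus_{v\text{ real}}\tau_{\ge2}R\Gamma(k_v,\mathbb T_L)$.

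Let $\bigcap^rH^1_L\subset Q_L\otimes\bigwedge^rH^1_L$ be Rubin's lattice. It consists of the elements on which $f_1\wedge\dots\wedge f_r$ is integral for all $f_i\in\operatorname{Hom}(H^1_L,\Lambda_L)$. Let $J_L$ be the Fitting ideal of the $G_k$-coinvariants of $\mathbb T_L^*$. It is the unit ideal unless $H^0(k,\bar T)\neq0$.

**Definition.** An *Euler system* is a family $c_L\in Q_L\otimes\bigwedge^rH^1_L$ such that $J_Lc_L\subset\bigcap^rH^1_L$ and
$$\operatorname{cor}(c_{L'})=\prod_{v\in S_{L'}\setminus S_L}P_v\cdot c_L\qquad(L\subset L').$$

For $r=1$, every Euler system in the sense of [Ru1] along the cyclotomic tower gives one.

Let $\mathcal Z_L$ be the image of $\det^{-1}_{\Lambda_L}C_L$ in $Q_L\otimes\bigwedge^rH^1_L$. The map is the canonical isomorphism on each field factor of $Q_L$ where $H^2(C_L)$ vanishes, and is zero on the other factors. A system is *basic* if $c_L\in\mathcal Z_L$ for all $L$.

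The omitted Euler factors are
$$\mathcal E=\prod_{v\in S_0,\ v\nmid p\infty}\det\bigl(1-\phi_v\mid T_{(v)}(-1)\otimes\mathcal O[[\operatorname{Gal}(\mathcal K/k)]]\bigr).$$
Here $T_{(v)}$ is the largest torsion-free quotient of $T$ on which the inertia subgroup of $G_{\mathcal K}\cap G_v$ acts trivially.

**Theorem A.** *Assume (H). There is an Euler system $z$ with $\mathcal Z_L=\Lambda_Lz_L$ for all $L$. Every Euler system $c$ satisfies*
$$\mathcal E\,c=\lambda\,z\qquad\text{for some }\lambda\in\mathcal O[[\operatorname{Gal}(\mathcal K/k)]].$$

No element $\tau$ is needed. Nothing is assumed about $\mu$-invariants, trivial zeros or the weak Leopoldt conjecture.

Some positivity is necessary. Take $k=\mathbb Q$, $S_0=\{p,\infty\}$ and $T=\mathbb Z_p(1)\oplus T'$. Here $T'=\mathbb Z_p(1)\otimes\chi^{-1}$, with $\chi$ an odd character occurring in the $p$-class group of $\mathbb Q(\mu_p)$. Multiply the basic system of $\mathbb Z_p(1)$ by $\prod_{v\in S_L\setminus S_0}\det(1-\phi_v\mid\mathbb T'_L(-1))$, using fixed lifts $\phi_v$. The result is an Euler system for $T$ that is not basic at $k_\infty$.

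### 1.3. Applications

**Corollary B.**

1. *Assume (H) and $r=1$. Let $c$ be an Euler system such that $c_{k_\infty}$ is a non-torsion class in $H^1_{k_\infty}$. Then*
$$X=\ker\Bigl(H^2(C_{k_\infty})\to\bigoplus_{v\in S_0,\ v\nmid p\infty}H^2(k_v,\mathbb T_{k_\infty})\Bigr)$$
*is torsion, and $\operatorname{char}X$ divides $\operatorname{char}(H^1_{k_\infty}/\Lambda_{k_\infty}c_{k_\infty})$.*

2. *Let $f$ be a newform of weight at least $2$, let $p$ be odd, and let $T$ be a stable lattice in a $p$-adic representation of $f$, with $\bar T$ irreducible. Let $\mathbf H^i(T)$ be the Iwasawa cohomology over $\mathbb Q(\mu_{p^\infty})$ and $Z(f,T)$ the module of zeta elements, as in [Ka, §12]. Then, at every height one prime $\mathfrak p$,*
$$\operatorname{length}\mathbf H^2(T)_{\mathfrak p}\le\operatorname{length}\bigl(\mathbf H^1(T)_{\mathfrak p}/Z(f,T)_{\mathfrak p}\bigr).$$

Kato's integral result [Ka, Thm. 12.5(4)] assumes that the image contains $\mathrm{SL}_2(\mathbb Z_p)$.

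Next let $k^s$ be the maximal abelian extension of $k$ split at infinity, and let $\mathcal K$ be its maximal pro-$p$ subextension. For a character $\chi$ of $\operatorname{Gal}(k^s/k)$ of finite order prime to $p$, put $T_\chi=\mathbb Z_p[\chi](1)\otimes\chi^{-1}$, with $S_0$ minimal. Put
$$\Omega_0=k\bigl(\mu_{p^\infty},(\mathcal O_k^\times)^{1/p^\infty}\bigr).$$
Call a character *exceptional* if it is non-trivial, factors through $\operatorname{Gal}(\Omega_0/k)$, and is trivial on $G_v$ for some $v\mid p$. There are finitely many exceptional characters, and none if $p$ is odd and unramified in $k$ (§7.2).

**Theorem C.** *Let $k$ be any number field and $p$ any prime.*

1. *The Euler systems for $T_\chi$ form a free $\mathbb Z_p[\chi][[\operatorname{Gal}(\mathcal K/k)]]$-module of rank one, generated by $z$.*
2. *Assume the $p$-part of the Rubin–Stark conjecture for all finite $K/k$ in $k^s$. Then the Rubin–Stark system is a generator for every $\chi$; that is, the equivariant cyclotomic main conjecture holds. Moreover, the $p$-part of the eTNC at $s=0$ holds for every such $K/k$ that has no exceptional character.*

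**Theorem D.** *If $K$ is any finite abelian extension of an imaginary quadratic field $k$, then the eTNC holds for $(h^0(\operatorname{Spec}K),\mathbb Z[\operatorname{Gal}(K/k)])$.*

The new primes in Theorem D are the non-split ones among $2$ and $3$. Theorem C(1) is $p$-adic: I do not claim the versions with $\mathbb Z$-coefficients in [BDSS] and [BBDS]. Euler systems of rank less than $r$ are not treated.

### 1.4. Method

We use no Kolyvagin derivatives. The ratio $c/z$ is a meromorphic function whose poles lie in the support of $H^2$. We add auxiliary primes at which Frobenius acts by the scalar $1+y$ and inertia by $1+yt_i$. After the divisor $y=0$ is removed, the variables $t_i$ deform a presentation of $H^2$ into a generic non-square matrix. Such a matrix drops rank only in codimension at least two, so the poles can lie only on $y=0$. Section 6 removes these remaining poles.

The limit process is Taylor–Wiles patching in Scholze's ultrafilter form, applied to Euler systems in [Sw] and [An]. The modules of §3 are the Alexander modules of Fox calculus. Localisation at height one primes follows [BG]. The use of tame cyclic extensions to avoid trivial zeros is adapted from [BBDS].

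## 2. Determinantal forms

Put $\rho=r+d$. In this section rings are commutative and Noetherian, and modules are finitely generated.

A *form* on an $A$-module $\mathcal A$ is a linear map $w:\bigwedge^\rho\mathcal A\to A$. Choose a surjection $A^a\to\mathcal A$ with $a\ge\rho$. Call $w$ *determinantal* if its pullback to $A^a$ is a linear combination of forms
$$x_1\wedge\dots\wedge x_\rho\longmapsto\det(u_1,\dots,u_{a-\rho},x_1,\dots,x_\rho),$$
where the $u_i$ are relations. A *$\rho$-presentation* is a presentation with $a$ generators and $a-\rho$ relations.

**Lemma 2.1.**

1. *Being determinantal is independent of the generators and is preserved by base change.*
2. *If $\mathcal A$ has a $\rho$-presentation, its determinantal forms are the multiples of one form $z$. The image of $z$ is the ideal of maximal minors.*
3. *Let $\mathcal T\to\mathcal A\to\mathcal A'\to0$ be exact, let $f\in\operatorname{Fitt}^0(\mathcal T)$, and let $w$ be determinantal on $\mathcal A'$. Then $fw$ is determinantal on $\mathcal A$.*
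4. *Let $A$ be local with residue field $F$, and let $\mathcal B$ be a module over $B=A[[t_1,\dots,t_s]]$. Suppose $\mathcal B\otimes_BF[[t]]$ has a $\rho$-presentation whose matrix has full rank at every prime of height at most one. Then every form on $\mathcal B$ is determinantal.*

*Proof.* (1) As for Fitting ideals, it suffices to adjoin one generator mapping to zero. In one direction, add this generator to the $u_i$. In the other, restrict to $A^a$ and expand along the last coordinate. Base change carries relations to relations.

(2) This follows from multilinearity.

(3) Use generators of $\mathcal T$ together with lifts of generators of $\mathcal A'$. Relations of $\mathcal T$ and lifted relations of $\mathcal A'$ give block triangular determinants.

(4) Lift the generators and relations. This gives a surjection $\mathcal B'\to\mathcal B$, where $\mathcal B'$ has a $\rho$-presentation. Let $z$ be its form and $I$ the image of $z$. It suffices to show that every form $w$ on $\mathcal B'$ is a multiple of $z$. This is clear if $I=B$.

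Otherwise there are $f_1=z(\omega_1)$ and $f_2=z(\omega_2)$ whose images in $F[[t]]$ form a regular sequence. Since $B$ is flat over $A$, they form a regular sequence in $B$ [Ma, Cor. to Thm. 22.5]. Where $f_1$ is invertible, $\mathcal B'$ is locally free of rank $\rho$. Hence
$$f_1w(\omega)=w(\omega_1)z(\omega)\quad\text{for all }\omega,$$
first in $B[1/f_1]$ and then in $B$. Taking $\omega=\omega_2$ gives $w(\omega_1)=\lambda f_1$ with $\lambda\in B$. Thus $w=\lambda z$. ∎

## 3. Euler systems as forms

Write $\Lambda_L\cong\mathcal O[[\Gamma]][\Delta]$, where $\Gamma\cong\mathbb Z_p$ and $\Delta=\operatorname{Gal}(L/k_\infty)$. This ring is local, reduced and Gorenstein of dimension two. It has one height one prime containing $p$, which we call the *$\mu$-prime*. Its other height one localisations are discrete valuation rings.

No finite place splits completely in $k_\infty$. So, for finite $v$, some element of $G_v$ acts by a scalar of infinite order on the fibres of $\mathbb T_L$ and $\mathbb T_L(-1)$ at the $\mu$-prime. Consequently $J_L$ and the $P_v$ are units there, and $H^2(k_v,\mathbb T_L)=\mathbb T_L(-1)_{G_v}$ vanishes there. In particular,

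$$P_v\text{ is a non-zero-divisor in }\Lambda_L\text{ and in every }\Lambda_L/p^j.\tag{3.1}$$

Let $G$ be $G_S$ or $G_v$. Let $M$ be a finite free continuous representation of $G$ over a complete Noetherian local $\mathcal O$-algebra $A$ with finite residue field. The functor $Y\mapsto Z^1(G,M\otimes_AY)$ on finitely generated $A$-modules is represented by the Pontryagin dual $\mathcal A(G,M)$ of $Z^1(G,M\otimes A^\vee)$.

This *cocycle module* is finitely generated, because the residual cocycle space is finite. It commutes with base change. It is generated by the symbols $[g,\xi]$, for $g\in G$ and $\xi\in M^*$, on which a cocycle $x$ takes the value $\xi(x(g))$.

For $S\supset S_L$, let $\mathcal A_{L,S}$ be the quotient of $\mathcal A(G_S,\mathbb T_L)$ representing the cocycles with $x(\iota_v)\in T_v^-\otimes Y$ for all real $v$. This condition is automatic for odd $p$. Put $\mathcal A_L=\mathcal A_{L,S_L}$.

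Let $\partial_1,\dots,\partial_d$ be the coboundaries of a fixed basis of $T$. For $c\in Q_L\otimes\bigwedge^rH^1_L$, lift $c$ to cocycles and put
$$\tilde c=c\wedge\partial_1\wedge\dots\wedge\partial_d\in\operatorname{Hom}\bigl(\textstyle\bigwedge^\rho\mathcal A_L,Q_L\bigr).$$
This is independent of the lift. The map $c\mapsto\tilde c$ is injective, since $H^0(k,\mathbb T_L)=0$.

**Lemma 3.1.**

1. *$\tilde c$ takes values in $\Lambda_L$ if and only if $J_Lc\subset\bigcap^rH^1_L$.*
2. *$\mathcal A_{L,S}$ has a $\rho$-presentation whose size is bounded in terms of $T$, $S_0$ and $\#S$. Its determinantal forms are the pullbacks of the $\tilde z$ with $z\in\prod_{v\in S\setminus S_L}P_v\cdot\mathcal Z_L$.*

*Proof.* (1) Both conditions can be tested at height one primes. Over a discrete valuation ring, $\partial_1\wedge\dots\wedge\partial_d$ is a generator of $J_L$ times the wedge of a basis of the saturation of the coboundaries. The claim follows in that case.

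At the $\mu$-prime, $(\partial_i):\mathcal A_L\to\Lambda_L^d$ becomes split surjective. Let $\mathcal A'$ be its kernel there. Then $H^1_L$ localises to $(\mathcal A')^*$, and $\tilde c$ is integral exactly when $c$ is integral on $\bigwedge^r\mathcal A'$. Finally, $\mathcal A'\to(\mathcal A')^{**}$ is surjective over a one-dimensional Gorenstein ring.

(2) Let $D$ be the complex of normalised continuous cochains of $G_S$ in $\mathbb T_L$. If $p=2$, require for each real $v$ that $f(\iota_v)\in T_v^-\otimes\Lambda_L$ in degree one, and that $f(\iota_v,\dots,\iota_v)=0$ in higher degrees. This is a complex of flat modules that commutes with base change. For $S=S_L$ it represents $C_L$.

By Poitou–Tate and the global Euler characteristic formula [NSW, §§8.6–8.7], the residual complex of $D^{\ge1}$ has cohomology only in degrees one and two, and $h^1-h^2=\rho$. So $D^{\ge1}$ has a minimal model $\Lambda_L^a\to\Lambda_L^{a-\rho}$, whose transpose presents $\mathcal A_{L,S}$. Each prime added to $S_0$ increases $a=h^1$ by at most $d$.

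For $S=S_L$, the complex $C_L$ is represented by $\mathbb T_L\to\Lambda_L^a\to\Lambda_L^{a-\rho}$. Cramer's rule identifies the form of maximal minors with $\tilde z$, for a generator $z$ of $\mathcal Z_L$.

Adding a prime $v$ to $S$ adds, by the localisation triangle, the complex $[\mathbb T_L(-1)\xrightarrow{1-\phi_v}\mathbb T_L(-1)]$ in degrees one and two. This leaves $H^1$ unchanged and multiplies the image of the determinant by $P_v$. ∎

For $L\subset L'$ we have $\mathcal A_{L'}\otimes\Lambda_L=\mathcal A_{L,S_{L'}}$. Hence $\mathcal Z_{L'}$ maps onto $\prod P_v\cdot\mathcal Z_L$. Choosing generators inductively along a cofinal chain of levels gives the Euler system $z$ of Theorem A.

From now until §7, assume (H) and fix an Euler system $c$. We shall prove that $\mathcal Ec_L\in\Lambda_Lz_L$ for each $L$. This suffices: the solution sets of $\mathcal Ec_L=\lambda_Lz_L$ are compact, and by (3.1) they form an inverse system. By faithful flatness we may enlarge $\mathcal O$. So assume that the constituents of $V$ and of $\bar T$ are absolutely irreducible.

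## 4. Local conditions and the choice of Galois elements

Fix a finite set $\Sigma\supset S_0$ such that $\mathcal O_{k,\Sigma}$ is principal and $k(\mathfrak q)\subset\mathcal K$ for all $\mathfrak q\notin\Sigma$. The field
$$\Omega=k\bigl(\mu_{p^\infty},(\mathcal O_{k,\Sigma}^\times)^{1/p^\infty}\bigr)$$
is unramified outside $\Sigma$.

Suppose $\mathfrak q\notin\Sigma$ splits completely in $k(\mu_{p^N},(\mathcal O_{k,\Sigma}^\times)^{1/p^N})$. Class field theory gives a character
$$\chi_{\mathfrak q}:\operatorname{Gal}(k(\mathfrak q)/k)\to(\mathcal O_k/\mathfrak q)^\times/p^N\cong\mathbb Z/p^N$$
that is totally ramified at $\mathfrak q$ and trivial on $G_v$ for $v\in\Sigma$. Choose an inertia element $\sigma_{\mathfrak q}$ with $\chi_{\mathfrak q}(\sigma_{\mathfrak q})=1$. It generates the maximal pro-$p$ quotient of inertia.

Fix a level $L$, a quotient $R$ of $\Lambda_L$ by an intersection of minimal primes, and a height one prime $\mathfrak p$ of $R$. We work in one of two cases.

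* **Case ($\mu$).** $p\in\mathfrak p$.
* **Case (0).** $p\notin\mathfrak p$, and $R=\mathcal O[\psi][[\Gamma]]$ is given by a faithful character $\psi$ of $\Delta$. Moreover, $\psi(\gamma)^2\ne1$ for some inertia element $\gamma$ at a prime outside $\Sigma$.

The residue field $F$ of $\mathfrak p$ is a local field. Let $\mathcal O_F$ be its ring of integers and $\pi$ a uniformiser. Put $S=S_L$, $\mathbb T=\mathbb T_L\otimes R$ and $W=\mathbb T\otimes F$. Write $\mathcal A_R,w_R,z_R$ for the base changes of $\mathcal A_L,\tilde c_L,\tilde z_L$.

### 4.1. Local conditions

For $v\in S$ put $\mathcal A_v=\mathcal A(G_v,\mathbb T)$. Let $\mathcal T_v$ be its torsion submodule if $v\in S_0$, and zero otherwise. Put
$$\mathcal L_v=\operatorname{Hom}(\mathcal A_v/\mathcal T_v,F)\subset Z^1(G_v,W).$$
This space contains the coboundaries. For real $v$, killing $\mathcal T_v$ is the condition already imposed in §3, and $\mathcal L_v=T_v^-\otimes F$.

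For finite $v$, put $n_v=[k_v:\mathbb Q_p]$ if $v\mid p$, and $n_v=0$ otherwise. As in Lemma 3.1, the local Euler characteristic formula shows that $\mathcal A_v$ is presented by the transpose of a map $R^a\to R^{a-d(1+n_v)}$. The cokernel of this map is the torsion module $H^2(k_v,\mathbb T)$.

That cokernel vanishes at $\mathfrak p$ in case ($\mu$). It also vanishes at $\mathfrak p$ in case (0) when $v\notin S_0$, because $\psi$ is then ramified at $v$. In the remaining situation $R_{\mathfrak p}$ is a discrete valuation ring. So for every finite $v\in S$,

$$\dim\mathcal L_v=d(1+n_v),\qquad\operatorname{Fitt}^0(\mathcal T_v)_{\mathfrak p}=\operatorname{Fitt}^0H^2(k_v,\mathbb T)_{\mathfrak p}.\tag{4.1}$$

Filter $W$ using a composition series of $\bar T$ in case ($\mu$), and a decomposition of $V$ into irreducibles in case (0). Each graded piece $U$ is absolutely irreducible. Give each step and each graded piece the induced local conditions $\mathcal L_v(\cdot)$.

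For finite $v$ we have $\dim\mathcal L_v(U)=(1+n_v)\dim U$. In case (0) this holds because everything is a direct sum. In case ($\mu$) it holds because the local $H^2$ of each piece vanishes, so $Z^1(G_v,-)$ is exact on the filtration. Define
$$\rho(U)=\dim U+\sum_{v\in S}\bigl(\dim\mathcal L_v(U)-\dim U\bigr)=(1+r_2)\dim U+\sum_{v\text{ real}}\dim\mathcal L_v(U).$$
Then

$$\sum_U\rho(U)=\rho,\qquad\rho(U)>\dim U.\tag{4.2}$$

The inequality is the only use of (a), (b) or (c).

We need the Greenberg–Wiles formula [NSW, 8.7.9], written for cocycles. Let $M$ be a finite $p$-primary $G_S$-module, with local conditions $\mathcal L_v\subset Z^1(G_v,M)$ containing the coboundaries. If $\operatorname{Sel}^*$ is the dual Selmer group, then

$$\#Z^1_{\mathcal L}(G_S,M)=\#M\cdot\frac{\#\operatorname{Sel}^*}{\#H^0(k,M^\vee(1))}\prod_{v\in S}\frac{\#\mathcal L_v}{\#M}.\tag{4.3}$$

### 4.2. Galois elements

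Let $\Omega'$ be the compositum of $\Omega$, $L$ and the splitting field of $T$. Fix a generator of $\mathbb Z_p(1)$, so that the pairing of $U$ with $U^*(1)$ takes values in $F$.

**Lemma 4.1.** *There are $g_1,\dots,g_s\in G_{\Omega'}$ with the following property for every graded piece $U$. Let $b_1,\dots,b_e$ be a basis of the dual Selmer group $\operatorname{Sel}^*(U)\subset H^1(G_S,U^*(1))$. Then $Z^1_{\mathcal L}(G_S,U)$ has dimension $e+\rho(U)$. It contains independent elements $x_0,\dots,x_e$ such that the matrices*
$$\mathbf m(g_i)=\bigl(\langle x_j(g_i),b_l(g_i)\rangle\bigr)_{l,j}\qquad(1\le i\le s)$$
*span the space of all $e\times(e+1)$ matrices over $F$.*

*Proof.* Put $\mathcal H=\operatorname{Gal}(\Omega'/k)$. We claim that $U\not\cong U^*(1)$, and that $H^0(\mathcal H,-)$ and $H^1(\mathcal H,-)$ vanish on both modules.

In case (0), $\gamma$ is central in $\mathcal H$, since it fixes $\Omega$ and $T$. It acts on the two modules by the distinct scalars $\psi(\gamma)^{\mp1}\neq1$. The claim follows.

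In case ($\mu$), let $\mathcal H_0$ be the subgroup fixing $L$, $\mu_p$ and $\bar T$. It is a compact $p$-adic Lie group, so $\operatorname{Hom}(\mathcal H_0,\mathbb F_p)$ is finite. Some central element of $\mathcal H/\mathcal H_0$ acts trivially on this finite group, and acts on $U$ and $U^*(1)$ by inverse scalars of infinite order. Inflation–restriction gives the claim.

The dimension formula now follows from (4.3), applied to a lattice modulo growing powers of $\pi$. By (4.2) we can choose $x_0,\dots,x_e$ with independent cohomology classes. Restriction gives an equivariant homomorphism
$$(x,b):G_{\Omega'}\to U^{e+1}\oplus U^*(1)^e.$$
Its image spans the target over $F$. Otherwise Schur's lemma would give a linear relation among the restrictions of the $x_j$, or among those of the $b_l$. This is impossible, since restriction is injective on $H^1$.

Finally,
$$\mathbf m(gg')-\mathbf m(g)-\mathbf m(g')=\bigl(\langle x_j(g),b_l(g')\rangle+\langle x_j(g'),b_l(g)\rangle\bigr)_{l,j}.$$
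By bilinearity, the span of the $\mathbf m(g)$ contains $(\langle u_j,u_l'\rangle)$ for arbitrary $u_j\in U$ and $u'_l\in U^*(1)$. So it contains every matrix. Choose finitely many $g$ for each $U$ and take their union. ∎

Fix such elements and put $m=ds+1$.

## 5. The deformation argument

Fix a non-principal ultrafilter $\mathcal U$ on the positive integers. "Almost all $n$" and limits refer to $\mathcal U$.

Let $(A,\mathfrak m)$ be a complete Noetherian local ring with finite residue field, and put $A_n=A/\mathfrak m^n$. Given $A_n$-modules $\mathcal A_n$ with boundedly many generators, their *limit* is $\varprojlim_j\prod_{\mathcal U}\mathcal A_n/\mathfrak m^j$. It is finitely generated over $A$. For each $j$, its quotient by $\mathfrak m^j$ is isomorphic to $\mathcal A_n/\mathfrak m^j$ for almost all $n$. The construction is right exact and commutes with local base change. Sequences of elements, of forms, and of $\rho$-presentations of bounded size have limits.

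### 5.1. The first auxiliary primes

We choose a ring $A$ and primes $\mathfrak r_{j,n}\notin\Sigma\cup S$.

* In case ($\mu$), fix any $N\ge1$ and a prime $\mathfrak r$ with a character $\chi_{\mathfrak r}$ of order $p^N$. Put $A=R[y_1]/((1+y_1)^{p^N}-1)$, and $\mathfrak r_{1,n}=\mathfrak r$ for all $n$.
* In case (0), put $A=R[[y_1,y_2]]$. Choose distinct primes $\mathfrak r_{1,n},\mathfrak r_{2,n}$ with Frobenius elements tending to $\gamma$ in $G_{\Sigma\cup S}$. Since $\gamma$ fixes $\Omega$, we may take their characters of order so large that $(1+y_j)^{\chi_{\mathfrak r_{j,n}}}$ is defined in $A_n$.

In both cases $\delta=\lim_n\prod_jP_{\mathfrak r_{j,n}}\in R$ lies outside $\mathfrak p$. In case (0) it equals $(1-\psi(\gamma)^{-1})^{2d}$. Let $\mathfrak P\subset A$ be the inverse image of $\mathfrak p$ under $y_j\mapsto0$.

Let $L_n$ be the level generated by $L$ and the fields cut out by these characters. The twist of $\mathbb T\otimes_RA_n$ by $\prod_j(1+y_j)^{\chi_{\mathfrak r_{j,n}}}$ is a base change of $\mathbb T_{L_n}$. Let $(\mathcal A_A,w_A)$ be the limit of the corresponding base changes of $(\mathcal A_{L_n},\tilde c_{L_n})$. By Lemma 3.1, $\mathcal A_A$ has a $\rho$-presentation. Let $z_A$ be its form.

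If a module is unramified at $\mathfrak r$, any cocycle $x$ with values in it satisfies

$$(\phi_{\mathfrak r}-\mathrm N\mathfrak r)\,x(\sigma_{\mathfrak r})=0.\tag{5.1}$$

So $\delta$ kills the kernel of $\mathcal A_A\otimes_AR\to\mathcal A_R$. Together with the norm relation, this gives

$$\mathcal A_A\otimes_AR_{\mathfrak p}\cong\mathcal A_{R,\mathfrak p},\qquad w_A\mapsto\delta w_R.\tag{5.2}$$

**Proposition 5.1.** *Let $y$ be one of the $y_j$, and let $f\in\prod_{v\in S_0\text{ finite}}\operatorname{Fitt}^0(\mathcal T_v)_{\mathfrak p}$. Then $fy^mw_A\in A_{\mathfrak P}z_A$.*

### 5.2. Proof of Proposition 5.1

**Step 1: more primes.** Put $B=A[[t_1,\dots,t_s]]$ and $B_n=B/\mathfrak m_B^n$. For each $n$ choose distinct new primes $\mathfrak q_{1,n},\dots,\mathfrak q_{s,n}$, with Frobenius elements $\phi_{i,n}$, such that:

* $\phi_{i,n}\to g_i$ in $G_{\Sigma\cup S}$;
* $\chi_{\mathfrak r_{j,n}}(\phi_{i,n})$ is $1$ if $y_j=y$, and is $0$ otherwise.

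Chebotarev's theorem allows this, because the $\chi_{\mathfrak r_{j,n}}$ are totally ramified at distinct primes outside $\Sigma\cup S$.

Each $g_i$ fixes $\Omega'$. So we may also require that $\phi_{i,n}$ acts trivially on $\mathbb T\otimes_RB_n$, and that $\chi_{\mathfrak q_{i,n}}$ exists with order divisible by the exponent of $B_n\rtimes(1+\mathfrak m_{B_n})$. Let $M_n$ be the twist of $\mathbb T\otimes_RB_n$ by
$$\prod_j(1+y_j)^{\chi_{\mathfrak r_{j,n}}}\prod_i(1+yt_i)^{\chi_{\mathfrak q_{i,n}}}.$$
Let $S_n$ be $S$ together with all the auxiliary primes of index $n$.

On $M_n$, the element $\sigma_{i,n}=\sigma_{\mathfrak q_{i,n}}$ acts by $1+yt_i$. The element $\phi_{i,n}$ acts by $1+y$ times powers of the $1+yt_l$. This product equals $1+yu_{i,n}$, with $u_{i,n}\in1+(t)B$. Put $\theta_{i,n}=t_i/u_{i,n}$.

By the tame relation and our condition on the exponent, every cocycle $x$ in $M_n\otimes Y$ takes the same value on $\phi_{i,n}\sigma_{i,n}$ and on $\sigma_{i,n}\phi_{i,n}$. Therefore

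$$y\bigl(x(\sigma_{i,n})-\theta_{i,n}x(\phi_{i,n})\bigr)=0.\tag{5.3}$$

**Step 2: the limit form.** The twisting character is trivial on $G_v$ for $v\in S_0$. So we may form the quotient $\mathcal B_n$ of $\mathcal A(G_{S_n},M_n)$ by the images of the $\mathcal T_v\otimes_RB_n$.

The Euler system defines a form on $\mathcal B_n$. Indeed, $M_n$ arises from a level with ring $\Lambda_L[H]$, for a finite group $H$, by base change through $R[H]$. Over $R[H]$, every form kills the $R$-torsion images of the $\mathcal T_v$.

Let $\mathcal B$, $w_B$ and $\theta_i$ be the limits. Put
$$\mathcal B^\theta=\mathcal B\big/\bigl([\sigma_i,\xi]-\theta_i[\phi_i,\xi]\ :\ 1\le i\le s,\ \xi\in T^*\bigr),$$
where the symbols are the limits of those at index $n$. By (5.3), $yw_B$ descends to $\mathcal B^\theta$.

Setting $t=0$ imposes the unramified condition at the $\mathfrak q_{i,n}$. So $\mathcal B^\theta/(t)$ is $\mathcal A_A$ modulo the images of the $\mathcal T_v\otimes_RA$. By the norm relation, $w_B$ specialises to $(-y)^{ds}w_A$.

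By Lemma 2.1(1)–(3), it suffices to prove that every form on $\mathcal B^\theta\otimes_BA_{\mathfrak P}[[t]]$ is determinantal. We verify the hypothesis of Lemma 2.1(4).

Put $Z=\operatorname{Hom}_B(\mathcal B,F)$, where the $y_j$ and $t_i$ act on $F$ by zero. Modulo the $y_j$, the twisting character is trivial. Hence $\mathcal B^\theta\otimes_BF[[t]]$ is presented by the transpose of
$$\Theta:Z\otimes_FF[[t]]\to W^s\otimes_FF[[t]],\qquad x\mapsto\bigl(x(\sigma_i)-\theta_ix(\phi_i)\bigr)_i .$$
We shall prove:

* (I) $\dim Z\ge\rho+ds$;
* (II) $\dim\ker(\Theta\otimes\kappa)\le\rho$, whenever $\kappa$ is the residue field of a prime of $F[[t]]$ of height at most one.

Together these give $\dim Z=\rho+ds$ and the required full rank.

**Step 3: proof of (I).** Put $Y_j=\mathcal O_F/\pi^j$ and $M=\mathbb T\otimes_RY_j$. For almost all $n$, the group $\operatorname{Hom}(\mathcal B,Y_j)$ has the same order as $\operatorname{Hom}(\mathcal B_n,Y_j)$. Count the elements of the latter that are unramified at the first auxiliary primes, using (4.3).

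At $v\in S$, the local condition $\operatorname{Hom}(\mathcal A_v/\mathcal T_v,Y_j)$ has at least $(\#Y_j)^{\dim\mathcal L_v}$ elements. At each $\mathfrak q_{i,n}$ there are $(\#M)^2$ local cocycles. Finally $\#H^0(k,M^\vee(1))$ is bounded in $j$, because $H^0(k,W^*(1))=0$. Hence $\#\operatorname{Hom}(\mathcal B,Y_j)\gg(\#Y_j)^{\rho+ds}$, which proves (I).

**Step 4: limit cocycles.** Put $\Pi=\prod_nG_k$. It contains $G_k$ diagonally, and it contains the elements $\sigma_i=(\sigma_{i,n})_n$ and $\phi_i=(\phi_{i,n})_n$.

Let $U$ be a step or a graded piece of the filtration of $W$, with its induced $\mathcal O_F$-lattice $U^\circ$. A *limit cocycle* is a scalar multiple of a map $x:\Pi\to U^\circ$ with the following property. For each $j$ there are $x_n\in Z^1(G_{S_n},U^\circ/\pi^j)$ such that
$$x((h_n)_n)\equiv\lim_nx_n(h_n)\pmod{\pi^j}\qquad\text{for all }(h_n)_n\in\Pi.$$
Let $Z(U)$ be the space of limit cocycles with $x|_{G_v}\in\mathcal L_v(U)$ for all $v\in S$. Evaluation on symbols embeds $Z$ in $Z(W)$, and $\Theta$ is defined on each $Z(U)$.

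Suppose $x$ takes values in a saturated stable sublattice. Then almost all $x_n$ take values in its reduction, since otherwise we could choose a witness $h_n$ for each bad $n$. So $Z(-)$ is left exact on the filtration. By (4.2), it suffices to prove for each graded piece $U$ that

$$\dim\ker\bigl(\Theta\otimes\kappa\text{ on }Z(U)\otimes\kappa\bigr)\le\rho(U).\tag{5.4}$$

We need two facts about $x\in Z(U)$. We may scale $x$ to be integral. By (5.1) and $\delta\notin\mathfrak p$, it vanishes on the inertia elements of the first auxiliary primes. Thus, for each $j$, almost all $x_n$ are unramified at those primes.

*First fact.* The kernel of $\beta:x\mapsto(x(\sigma_i))_i$ on $Z(U)$ is $Z^1_{\mathcal L}(G_S,U)$. Indeed, if $\beta(x)=0$, almost all $x_n$ lie in the finite set $Z^1(G_S,U^\circ/\pi^j)$, and so almost all are equal. The converse is clear. On this kernel $x(\phi_i)=x(g_i)$. In particular, $Z(U)$ is finite-dimensional.

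*Second fact.* There are $\varepsilon_i\in\mathbb Z_p^\times$ such that

$$\sum_i\varepsilon_i\langle x(\sigma_i),b(g_i)\rangle=0\qquad(x\in Z(U),\ b\in\operatorname{Sel}^*(U)).\tag{5.5}$$

To see this, scale $b$ to be integral and apply global reciprocity to $x_n\cup b$. For $v\in S$ the set $Z^1(G_v,U^\circ/\pi^j)$ is finite, so $x_n|_{G_v}$ is the reduction of $x|_{G_v}$ for almost all $n$. The local term at $v$ then vanishes by orthogonality, since $H^2(k_v,\mathcal O_F(1))$ is torsion-free.

At $\mathfrak q_{i,n}$ the action is trivial and $b$ is unramified. The local term there is $\varepsilon_{i,n}\langle x_n(\sigma_{i,n}),b(\phi_{i,n})\rangle$, where the unit $\varepsilon_{i,n}$ depends only on $\sigma_{i,n}$. Taking the limit in $n$, and then in $j$, gives (5.5).

**Step 5: proof of (5.4).** Compose $\Theta$ with a projection of $U^s$ onto $\beta(Z(U))$. The composite is surjective modulo $(t)$, and hence split surjective. Its kernel $\mathcal N$ is free over $F[[t]]$, and $\mathcal N/(t)=Z^1_{\mathcal L}(G_S,U)$. So $\mathcal N$ has rank $e+\rho(U)$, in the notation of Lemma 4.1.

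The kernel in (5.4) lies in $\mathcal N\otimes\kappa$. If $e=0$ we are done. Otherwise, by (5.5), its elements satisfy the $e$ equations
$$\sum_i\varepsilon_i\theta_i\langle x(\phi_i),b_l(g_i)\rangle=0\qquad(1\le l\le e).$$
Choose a basis of $\mathcal N$ that begins with lifts of $x_0,\dots,x_e$. The first $e+1$ columns of this system form the matrix
$$\sum_i\varepsilon_it_i\,\mathbf m(g_i)+O(t^2).$$
By Lemma 4.1, its entries are part of a regular system of parameters of $F[[t]]$. So it is a generic $e\times(e+1)$ matrix, and its maximal minors generate an ideal of height two. It therefore has rank $e$ over $\kappa$. This proves (5.4), hence (II), and hence the proposition. ∎

## 6. Proof of Theorem A

We first cancel the factor $y^m$.

**Lemma 6.1.** *In case (0), suppose that $H^2(k_v,\mathbb T)_{\mathfrak p}=0$ for all $v\mid p$. Then $\mathcal Ew_R\in R_{\mathfrak p}z_R$.*

*Proof.* For $v\in S_0$ with $v\nmid p\infty$, the module $H^2(k_v,\mathbb T)_{\mathfrak p}$ is a quotient of the cokernel of $1-\phi_v$ on $T_{(v)}(-1)\otimes R_{\mathfrak p}$. By (4.1), we may therefore take $f=\mathcal E$ in Proposition 5.1. This gives
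$$\mathcal Ey_j^mw_A=\lambda_jz_A\qquad(j=1,2)$$
over the regular local ring $A_{\mathfrak P}$. If $z_A=0$, then $\mathcal Ew_A=0$. Otherwise $y_2^m\lambda_1=y_1^m\lambda_2$, so $y_1^m$ divides $\lambda_1$. In both cases $\mathcal Ew_A$ is determinantal. Now apply (5.2). ∎

**Lemma 6.2.** *In case ($\mu$), suppose that $z_R$ is non-zero at every minimal prime of $R$. Then $w_R\in R_{\mathfrak p}z_R$.*

*Proof.* The ring $R_{\mathfrak p}$ has dimension one, so some $p^a$ is a value of $z_R$ over $R_{\mathfrak p}$. Neither $a$ nor $m$ depends on the integer $N$ of §5.1.

Given $j$, choose $N$ so large that $A_{\mathfrak P}=R_{\mathfrak p}[y]/((1+y)^{p^N}-1)$ maps onto
$$R_{\mathfrak p}[y]/(p^{j+am},y^{m+1}).$$
By (4.1) we may take $f=1$ in Proposition 5.1, so $y^mw_A=\lambda z_A$. By (5.2) we may scale $z_A$ so that it reduces to $z_R$.

Choose $\omega$ with $z_A(\omega)\equiv p^a\pmod y$. Then $p^{am}\in(z_A(\omega),y^m)$ and $\lambda z_A(\omega)\in(y^m)$. Hence $p^{am}\lambda\in(y^m)$. Since $R_{\mathfrak p}$ has no $p$-torsion,
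$$\lambda\equiv\lambda_my^m\pmod{(p^j,y^{m+1})}\qquad\text{for some }\lambda_m\in R_{\mathfrak p}.$$
Comparing coefficients of $y^m$ gives $\delta w_R\equiv\lambda_mz_R\pmod{p^j}$. Here $\delta$ is a unit and $j$ is arbitrary. Krull's intersection theorem, applied to the module of forms modulo $R_{\mathfrak p}z_R$, gives the result. ∎

The extra conditions in Lemma 6.1 are removed by one more tame extension.

**Lemma 6.3.** *There is a sequence of distinct primes $\mathfrak l$, with cyclic extensions $K_{\mathfrak l}\subset k(\mathfrak l)$ of $k$ whose degrees tend to infinity, with the following property. The inertia group at $\mathfrak l$ and the decomposition groups above $p$ have bounded index in $\operatorname{Gal}(K_{\mathfrak l}/k)$. If a given finite order character $\psi$ is non-trivial on $G_{\Omega_0}$, we may also require $\psi(\phi_{\mathfrak l})\ne1$.*

*Proof.* Let $h$ be the class number of $k$, and write $v^h=(\alpha_v)$ for $v\mid p$. The kernel of
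$$k^\times\otimes\mathbb Q_p/\mathbb Z_p\to k(\mu_{p^\infty})^\times\otimes\mathbb Q_p/\mathbb Z_p$$
has finite exponent, and $\alpha_v$ has non-zero valuation at $v$. By Kummer theory, $\Omega_0(\alpha_v^{1/p^\infty})/\Omega_0$ is therefore infinite.

Closed subgroups of infinite index have measure zero. So some $g\in G_{\Omega_0}$ is non-trivial on each of these extensions, and satisfies $\psi(g)\ne1$ if required. Choose primes $\mathfrak l$ with $\phi_{\mathfrak l}\to g$.

There are then integers $N\to\infty$ such that $\mathrm N\mathfrak l\equiv1\pmod{p^N}$ and all units are $p^N$-th powers modulo $\mathfrak l$. Moreover, each $\alpha_v$ generates a subgroup of bounded index in $(\mathcal O_k/\mathfrak l)^\times/p^N$. Sending an ideal $\mathfrak a$ to a generator of $\mathfrak a^h$ defines a homomorphism from the ray class group to this cyclic group. It sends inertia onto the $h$-th powers, and $v$ to $\alpha_v$. Let $K_{\mathfrak l}$ be the field it cuts out. ∎

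*Proof of Theorem A.* Fix any level $L$. Take $\mathfrak l\notin\Sigma\cup S_L$ from Lemma 6.3, and put $L'=LK_{\mathfrak l}$ and $H=\operatorname{Gal}(L'/L)$.

The group $H$ is cyclic, and its order tends to infinity with $\mathfrak l$. Inertia at $\mathfrak l$ has bounded index in $H$. So does the image of $G_L\cap G_v$ for $v\mid p$, because the residue fields of $L$ above $p$ are finite.

Only finitely many characters occur as quotients of $V(-1)\otimes\bar{\mathbb Q}_p$ restricted to $G_L\cap G_v$. We can therefore choose a subgroup $H'\subset H$, of index bounded independently of $\mathfrak l$, with the following property. If a character $\psi$ of $\operatorname{Gal}(L'/k_\infty)$ is non-trivial on $H'$, then $\psi^2$ is ramified at $\mathfrak l$, and
$$(V(-1)\otimes\psi^{-1})_{G_L\cap G_v}=0\qquad\text{for all }v\mid p.$$

Put $\nu=\sum_{h\in H'}h$ and $R=\Lambda_{L'}/\nu$. This ring is reduced, and its components correspond to the characters just described. For each of them, Lemma 6.1 applies at the level cut out by $\psi$. On passing from that level to $L'$, both $c$ and $z$ acquire the same Euler factors. Hence $\mathcal Ew_R\in R_{\mathfrak p}z_R$ for every height one prime $\mathfrak p$ not containing $p$.

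In particular, $\mathcal Ew_R$ vanishes on each component where $z_R$ does. Let $R'$ be the image of $R$ in the product of the other components. Over $R'$ we have $\mathcal Ew=\lambda z$ for a unique $\lambda$ in the total ring of fractions. By the preceding paragraph and Lemma 6.2, $\lambda$ is integral at every height one prime. The ring $R'$ is finite free over $\mathcal O[[\Gamma]]$, so $\lambda\in R'$. If there are no such components, take $\lambda=0$.

Lift $\lambda$ to $\Lambda_{L'}$. The form $\mathcal E\tilde c_{L'}-\lambda\tilde z_{L'}$ takes values in $\nu\Lambda_{L'}$. Projecting to level $L$, we find that
$$P_{\mathfrak l}\,(\mathcal E\tilde c_L-\lambda\tilde z_L)\quad\text{takes values in }\#H'\cdot\Lambda_L.$$
By (3.1) we may cancel $P_{\mathfrak l}$. As $\mathfrak l$ varies, $\#H'$ tends to infinity. Krull's theorem gives $\mathcal Ec_L\in\Lambda_Lz_L$, as required. ∎

## 7. Proofs of the applications

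### 7.1. Corollary B

(1) Shrink $\mathcal K$ so that it is unramified at the places of $S_0$ not above $p$. We omit the subscript $k_\infty$. Theorem A gives $z\ne0$, so $H^2(C)$ is torsion. The containment $\mathcal Ec\in\mathcal Z$ then says that
$$\operatorname{char}H^2(C)\ \text{ divides }\ \mathcal E\cdot\operatorname{char}(H^1/\Lambda c).$$
By Poitou–Tate, the map defining $X$ is surjective. By local duality, its target has characteristic ideal $(\mathcal E)$. Cancel $\mathcal E$.

(2) The representation $\bar T$ is odd and irreducible, and $p$ is odd, so it is absolutely irreducible. Thus every twist of $T$ by a character of $\operatorname{Gal}(\mathbb Q(\mu_p)/\mathbb Q)$ satisfies (b), with $r=1$. The modules $X$ of these twists are the components of $\mathbf H^2(T)$.

All stable lattices are homothetic. By [Ka, Thm. 12.6 and Ex. 13.3], a submodule of finite index in $Z(f,T)$ is generated by classes in $\mathbf H^1(T)$ that extend to Euler systems. The module $\mathbf H^1(T)$ is torsion-free of rank one [Ka, Thm. 12.4]. So at each height one prime, one of these classes generates $Z(f,T)_{\mathfrak p}$. Apply (1). ∎

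### 7.2. Theorems C and D

We first justify the remark on exceptional characters. The group $\operatorname{Gal}(\Omega_0/k(\mu_{p^\infty}))$ is a sum of copies of $\mathbb Z_p(1)$. So the maximal abelian subextension of $\Omega_0/k$ is finite over $k(\mu_{p^\infty})$, and its decomposition groups above $p$ are open. If $p$ is odd and unramified in $k$, this subextension is $k(\mu_{p^\infty})$, which is totally ramified above $p$.

*Proof of C(1).* The representation $T_\chi$ satisfies (b), with $r$ the number of infinite places. At each $v\in S_0$ not above $p\infty$, the character $\chi$ remains ramified over $\mathcal K$. Hence $\mathcal E=1$, and Theorem A shows that $z$ generates all Euler systems. By Iwasawa's theorem $H^2(C_L)$ is torsion, so each $z_L$ has zero annihilator. ∎

For C(2), we recall the standard formalism from [BKS] and [BDSS, §3]. Fix an isomorphism $\mathbb C\cong\mathbb C_p$. Let $K/k$ be finite in $k^s$, with group $G$. Let $S$ contain the infinite places, the ramified places and at least one finite place. Let $\mathfrak t\notin S$ be a prime not dividing $2p\operatorname{disc}(k)$.

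* There is a complex $C_{K,S,\mathfrak t}=[\mathcal P\to\mathcal P]$ of finite free $\mathbb Z_p[G]$-modules, compatible with descent. Its kernel $\mathcal U_{K,S,\mathfrak t}$ is the $p$-completed group of $S$-units congruent to $1$ modulo $\mathfrak t$. Its cokernel $H^1$ is an extension of the degree zero divisors above $S$ by the $S$-ray class group modulo $\mathfrak t$, both tensored with $\mathbb Z_p$.
* The determinants of these complexes have compatible bases. The zeta element is $\xi_K$ times the chosen basis, where the $\xi_K\in\mathbb C_p[G]^\times$ are compatible and independent of $S$ and $\mathfrak t$. They therefore define a function $\xi(\psi)$ on finite order characters.
* The $p$-part of the eTNC says that $\xi_K\in\mathbb Z_p[G]^\times$. The class number formula says that $\prod_{\psi\in\widehat G}\xi(\psi)\in\mathbb Z_p^\times$.
* The chosen basis gives an element
$$z_{K,S,\mathfrak t}\in\textstyle\bigcap^r\mathcal U_{K,S,\mathfrak t}=\ker\bigl(\bigwedge^r\mathcal P\to\mathcal P\otimes\bigwedge^{r-1}\mathcal P\bigr),$$
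whose coordinates generate $\operatorname{Fitt}^r(H^1)$. The Rubin–Stark element is $\eta_{K,S,\mathfrak t}=\xi_Kz_{K,S,\mathfrak t}$. The $p$-part of the Rubin–Stark conjecture [Ru2] says that it lies in the same lattice.

*Proof of C(2).* Take $\chi$-parts and pass to the limit over $K\subset Lk_\chi$, with $S=S_L$. Here $k_\chi$ is the field cut out by $\chi$. The displayed kernel commutes with this limit.

By Artin–Verdier duality, the limit of the complexes without $\mathfrak t$ differs from $C_L[1]$ only by a free quotient of rank $r$ of its top cohomology, coming from the infinite places. For $p=2$, note that $H^2(\mathbb R,\mathbb Z_2(1))=0$, so that $C_L=\tau_{\le2}R\Gamma(G_{S_L},\mathbb T_L)$.

Put $\delta_{\mathfrak t}=\det(1-\phi_{\mathfrak t}\mid\mathbb T_L)$. The limit of the $z_{K,S,\mathfrak t}$ is then $\delta_{\mathfrak t}z_L$, for a basic generator $z$. The limit of the $\eta_{K,S,\mathfrak t}$ is $\delta_{\mathfrak t}c_L\in\bigcap^rH^1_L$, with $c_L$ independent of $\mathfrak t$. By Chebotarev's theorem the $\delta_{\mathfrak t}$ generate $J_L$. So $c$ is an Euler system.

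Apply C(1) for all $\chi$. This gives $\lambda\in\mathbb Z_p[[\operatorname{Gal}(k^s/k)]]$ with $c=\lambda z$ on every component. Let $\psi$ be non-trivial on $G_v$ for all $v\mid p$. If $S$ consists of the places above $p\infty$ and those ramified in $k_\psi$, then the $\psi$-component of $z_{k_\psi,S,\mathfrak t}$ is non-zero. Hence

$$\xi(\psi)=\lambda(\psi)\qquad\text{if }\psi(G_v)\ne1\text{ for all }v\mid p.\tag{7.1}$$

Divide the class number formulas for two consecutive high layers of $k_\chi k_\infty/k_\chi$. All characters in the quotient satisfy (7.1). So a product of integral values $\lambda(\psi)$ is a unit, and each factor is a unit. The $\chi$-component of $\lambda$ lies in a local ring, so it is a unit. This proves the first assertion.

We now extend (7.1) to every $\psi$ that is trivial, or is non-trivial on $G_{\Omega_0}$. Choose $\mathfrak l$ as in Lemma 6.3, with $\psi(\phi_{\mathfrak l})\neq1$ if $\psi\ne1$. Put $K=k_\psi K_{\mathfrak l}$. Let $S$ consist of $\mathfrak l$, the infinite places, and the primes ramified in $k_\psi$. Keep $\mathfrak t$ fixed.

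Let $H'$ be the intersection of $\operatorname{Gal}(K/k_\psi)$ with all decomposition groups above $p$. Its order tends to infinity with $\mathfrak l$. By (7.1), the coordinates of $\eta_{K,S,\mathfrak t}-\lambda z_{K,S,\mathfrak t}$ are $H'$-invariant elements of $\mathbb Z_p[G]$. They are therefore multiples of the norm element of $H'$. Applying $\psi$ gives
$$(\xi(\psi)-\lambda(\psi))\cdot\operatorname{Fitt}^r\bigl(H^1(C_{k_\psi,S,\mathfrak t})\otimes\mathbb Z_p[\psi]\bigr)\subset\#H'\cdot\mathbb Z_p[\psi].$$

By the choice of $S$, the module here has rank $r$. Its torsion is bounded as $\mathfrak l$ varies. Indeed, the class group term is a quotient of a fixed ray class group, and there are only finitely many possibilities for the divisor module. Thus $\xi(\psi)=\lambda(\psi)$.

This equality now holds for all non-exceptional $\psi$. If $K/k$ has no exceptional character, then $\xi_K$ is the image of the unit $\lambda$. ∎

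*Proof of Theorem D.* Fix any $p$. Here $k^s=k^{\mathrm{ab}}$ and $r=1$. The Rubin–Stark conjecture is Stark's theorem on elliptic units [Ta, Ch. IV, Prop. 3.9], [Ru2, Prop. 2.5]. So the preceding proof applies.

Also $\Omega_0=k(\mu_{p^\infty})$ is abelian over $\mathbb Q$. The eTNC for abelian extensions of $\mathbb Q$ holds by [BG] and, at $p=2$, by [Fl]. By restriction to a subgroup, it holds for each $k(\mu_{p^n})/k$. Thus $\xi$ defines an element of $\mathbb Z_p[[\operatorname{Gal}(\Omega_0/k)]]$.

This element agrees with $\lambda$ at all but finitely many finite order characters. By Weierstrass preparation it agrees with $\lambda$ at all of them, including the exceptional ones. Hence $\xi_K$ is the image of the unit $\lambda$ for every $K$. Since $p$ was arbitrary, the theorem follows. ∎
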